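\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,cite}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathfrak M}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\hd}{|\nabla|^{1/2}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\gd}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Dirac-wave maps in the critical Sobolev space]{Global Regularity for Two-Dimensional Dirac-Wave Maps in the Critical Sobolev Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We put the supersymmetric sigma model on $\R^{1+2}$ in a first order form with nonlinearities of wave maps type, and estimate them in adapted $U^2$ spaces after a change of gauge. This gives global regularity, and scattering in that gauge, for every compact target and smooth data which are small in the critical space $\dot H^1\times L^2\times\dot H^{1/2}$.
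\end{abstract}

\maketitle

\section{Introduction}

We prove in this paper that Dirac-wave maps from $\R^{1+2}$ into a compact manifold, with or without curvature term, stay smooth for all time if their data are small in the critical Sobolev space.

Let us first write down the equations. Let $(M,g)$ be a closed Riemannian manifold with curvature tensor $R$, isometrically embedded in $\R^m$. Set
\[
A^0=I,\quad A^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad A^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \gamma^\alpha=-iJA^\alpha .
\]
The unknowns are a map $\phi:\R^{1+2}\to M$ and a vector spinor $\psi\in\mathbb C^2\otimes T_\phi M$. With $\bar\psi=\psi^\dagger\gamma^0$, the Lagrangian of the supersymmetric sigma model with commuting spinors is
\[
\int_{\R^{1+2}}\operatorname{Re}\Big(g(\partial^\alpha\phi,\partial_\alpha\phi)+i\,g_{ab}\bar\psi^a\gamma^\alpha\nabla_\alpha\psi^b+c\,R_{acbd}(\bar\psi^a\psi^b)(\bar\psi^c\psi^d)\Big)\,dx\,dt .
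\]
Its Euler--Lagrange equations have the form
\begin{equation}\label{DWM}
\begin{aligned}
\nabla^\alpha\partial_\alpha\phi^e&=\operatorname{Re}\Big(ic_1R^e{}_{cab}(\bar\psi^a\gamma^\alpha\psi^b)\partial_\alpha\phi^c+c_2\nabla^eR_{acbd}(\bar\psi^a\psi^b)(\bar\psi^c\psi^d)\Big),\\
i\gamma^\alpha\nabla_\alpha\psi^e&=c_3R^e{}_{cbd}(\bar\psi^c\psi^d)\psi^b .
\end{aligned}
\end{equation}
Solutions are called Dirac-wave maps if $c=0$, so that $c_2=c_3=0$, and Dirac-wave maps with curvature term otherwise. Normalizations vary in the literature, and we allow arbitrary real constants $c_1,c_2,c_3$.

We now reduce \eqref{DWM} to a first order system. For a one-form $\eta$ and for $\xi,\zeta\in\mathbb C^2$, put
\[
\D=A^\alpha\partial_\alpha,\qquad A(\eta)=\eta_0I+\eta_jA^j,\qquad\tilde A(\eta)=\eta_0I-\eta_jA^j,\qquad \xi\wedge\zeta=\xi_1\zeta_2-\xi_2\zeta_1 .
\]
Let $\Pi$ be the orthogonal projection onto $TM$, extended to a smooth symmetric matrix function on $\R^m$. On tangent fields we have $\nabla=d+\Omega$, where
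\[
\Omega=\varpi(\phi)d\phi,\qquad \varpi=\Pi\,d\Pi-d\Pi\,\Pi\ \text{ is antisymmetric}.
\]
The matrix $\Phi=\tilde A(d\phi)$ satisfies $A^\alpha\nabla_\alpha\Phi=(\nabla_t\partial_t\phi-\nabla_j\partial_j\phi)I$. After splitting $\psi$ into real and imaginary parts, \eqref{DWM} therefore becomes
\begin{equation}\label{sys}
\begin{cases}
(\D+A(\Omega))\Phi=H(\phi)\ip{A(d\phi)\psi,\psi}I+H(\phi)(\psi\wedge\psi)(\psi\wedge\psi)I,\\
(\D+A(\Omega))\psi=H(\phi)(\psi\wedge\psi)J\psi .
\end{cases}
\end{equation}
The right sides stand for finite sums. In each term $H$ is some smooth function, $d\phi$ is the differential of a component of $\phi$, and each $\psi$ is some $\R^2$-valued component of the spinor.

The system is invariant under $(\phi,\psi)\mapsto(\phi(\lambda t,\lambda x),\lambda^{1/2}\psi(\lambda t,\lambda x))$. The critical space for $(\phi,\partial_t\phi,\psi)$ is thus $\dot H^1\times L^2\times\dot H^{1/2}$. The conserved energy has no sign.

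The elliptic version of the model was introduced by Chen--Jost--Li--Wang \cite{CJLW} and Chen--Jost--Wang \cite{CJW}. For the hyperbolic problem, global existence was proved on $\R^{1+1}$ by Han \cite{Han}, see also Branding \cite{Br}. Branding--Kr\"oncke \cite{BK} proved it for small data of high regularity on sufficiently fast expanding spacetimes. On $\R^{1+2}$ the critical theory is known for the two halves of the system separately. For wave maps, Tataru \cite{Ta1} treated the critical Besov space, and the energy space was reached by Tao \cite{Tao} for spheres, by Krieger \cite{Kr} for the hyperbolic plane and by Tataru \cite{Ta2} for general targets. The cubic Dirac equation in $H^{1/2}$ was treated by Bournaveas--Candy \cite{BC} and Bejenaru--Herr \cite{BH}. To our knowledge the coupled system has remained open at critical regularity, even in Besov spaces.

Our result is the following.

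\begin{theorem}\label{main}
There exists $\ep_0=\ep_0(M,c_1,c_2,c_3)>0$ with the following property. Let $\phi_0:\R^2\to M$, $\phi_1\in T_{\phi_0}M$ and $\psi_0\in\mathbb C^2\otimes T_{\phi_0}M$ be smooth and equal to $(p,0,0)$ outside a compact set, for some $p\in M$. If
\[
\ep:=\|\nabla\phi_0\|_{L^2}+\|\phi_1\|_{L^2}+\|\psi_0\|_{\dot H^{1/2}}\le\ep_0,
\]
then \eqref{DWM} has a unique global smooth solution with $(\phi,\partial_t\phi,\psi)|_{t=0}=(\phi_0,\phi_1,\psi_0)$, and
\[
\|d\phi\|_{L^\infty_tL^2_x}+\|\psi\|_{L^\infty_t\dot H^{1/2}_x}\ls\ep .
\]
Moreover, there is a smooth gauge $G:\R^{1+2}\to O(m)$ such that $G\Phi$ and $G\psi$ approach solutions of $\D u=0$ as $t\to\pm\infty$, in $L^2$ and in $\dot H^{1/2}$ respectively.
\end{theorem}

As in \cite{Tao}, this is a statement about smooth solutions, and we do not discuss the flow on rough data. Smallness is needed, since wave maps into $\mathbb S^2$ can blow up \cite{RR}.

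We follow the strategy of Zhang--Zhou \cite{ZZ} for incompressible elastodynamics. They rewrite their system so that its nonlinearities become the wave maps type expressions $uv$ and $u\Box v$, and then work in the adapted $U^2$ spaces of Candy--Herr \cite{CH}. For \eqref{sys} the corresponding expression is
\begin{equation}\label{null}
A(du)\zeta=\D(u\zeta)-u\D\zeta .
\end{equation}
By Cramer's rule its entries are, up to sign, the wedge products of $\zeta$ with the columns of $\tilde A(du)$. So one null form governs both the map and the spinor.

The estimates of \cite{CH,ZZ} are summed in $\ell^1$ over frequencies. In the Sobolev space a renormalization is needed, and it does not preserve $U^2$. We therefore prove bilinear estimates in which one factor lies only in a weaker space $W$, which the gauge does preserve; see Theorem \ref{free}. They come from a $TT^*$ argument, Schur's test and the flux of the charge through light cones. Related physical space arguments appear in \cite{KRT,Tinv,GJT}, and characteristic energy estimates go back to \cite{Ta1}. Our gauge is Tao's \cite{Tao} with a continuous parameter, as in Sterbenz--Tataru \cite{ST}, and we compute it by parallel transport, as for the caloric gauge \cite{Tcal}.

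Section 2 fixes the notation. Section 3 introduces the function spaces and proves the multilinear estimates, and Section 4 deduces Theorem \ref{main} from them.

\section{Notations}

The constants in $\ls$ and $\sim$ may depend on $M$, the $c_j$ and the functions $H$, but not on frequencies or on the length of the time interval. We write $z=(t,x)$, $L^qL^r=L^q_tL^r_x$ and $L^q=L^qL^q$. From now on $\nabla$ is the spatial gradient and $d$ is the space-time differential. A spinor is a $\mathbb C^2$-valued function, $u^i$ is one of its components, and $\ip{\cdot,\cdot}$ is the bilinear dot product. Norms of matrices and of families of spinors are summed over columns and members.

Fix a smooth radial bump $\beta_0$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Put $P_{\le r}=\beta_0(|\nabla|/r)$ for $r>0$. For $\mu\in2^{\mathbb Z}$ let $f_{\le\mu}=P_{\le\mu}f$ and $f_\mu=f_{\le\mu}-f_{\le\mu/2}$. Frequency always means spatial frequency unless stated otherwise. Let $\tau_yf=f(\cdot-y)$ and $\delta_y=\tau_y-1$. We use the standard facts
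\begin{gather}
\hd f=-c\int_{\R^2}\delta_yf\,\frac{dy}{|y|^{5/2}},\qquad\|f\|^2_{\dot H^{1/2}}\sim\int_{\R^2}\|\delta_yf\|^2_{L^2_x}\frac{dy}{|y|^3},\label{half}\\
\|hf\|_{\dot H^{1/2}}\ls(\|h\|_{L^\infty_x}+\|\nabla h\|_{L^2_x})\|f\|_{\dot H^{1/2}}.\label{prodlaw}
\end{gather}
We also use two Fierz identities for vectors in $\mathbb C^2$:
\begin{gather}
\ip{e,\zeta}\xi=\ip{e,\xi}\zeta+(\xi\wedge\zeta)Je,\label{F1}\\
(\xi\wedge\xi')(\zeta\wedge w)=(\xi\wedge\zeta)(\xi'\wedge w)-(\xi'\wedge\zeta)(\xi\wedge w).\label{F2}
\end{gather}

\section{Function spaces}

\subsection{The $U^2$ and $V^2$ spaces}
Let $S(t)=\exp(-tA^j\partial_j)$, which is a real unitary group. We call $S(t)f$ a free wave. The \emph{modulation} of $u$ is the time frequency of $S(-t)u(t)$, and we put
\[
Q_{\le\lambda}=S(t)\beta_0(|D_t|/\lambda)S(-t),\qquad Q_{>\lambda}=1-Q_{\le\lambda},\qquad Q_\lambda=Q_{\le\lambda}-Q_{\le\lambda/2}.
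\]
A function of modulation $\ls\lambda$ has space-time Fourier support within $O(\lambda)$ of the light cone.

An atom is a function $\sum_I1_I(t)S(t)f_I$, with finitely many disjoint intervals $I=[t_j,t_{j+1})$ and $\sum_I\|f_I\|_{L^2_x}^2=1$. The space $U^2$ consists of the $\ell^1$ combinations of atoms. The norm $\|w\|_{V^2}$ is the supremum of $\|w(t)\|_{L^2_x}$ plus the quadratic variation of $S(-t)w(t)$. We take the following facts from \cite{KT,HHK,CH}. First,
\begin{equation}\label{emb}
\|u\|_{L^\infty L^2}+\sup_\lambda\lambda^{\frac12}\|Q_{>\lambda}u\|_{L^2}\ls\|u\|_{V^2}\ls\|u\|_{U^2}\ls\sum_{\lambda\in2^{\mathbb Z}}\lambda^{\frac12}\|Q_\lambda u\|_{L^2},
\end{equation}
where $u\in L^2$ in the last inequality. Second, if $u\in C([0,T];L^2_x)$ and $\D u\in L^1L^2$, then
\begin{equation}\label{dual}
\|1_{[0,T)}u\|_{U^2}\ls\|u(0)\|_{L^2_x}+\sup_{\|w\|_{V^2}\le1}\Big|\int_0^T\!\!\int\ip{\D u,w}\Big|.
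\end{equation}
Finally, $\sum_\mu\|u_\mu\|_{U^2}^2\ls\|u\|_{U^2}^2$, as one checks on atoms.

\subsection{The solution spaces and their properties}
For $r>0$ define
\begin{align*}
\|\zeta\|_{W_r}&=\|\zeta\|_{L^\infty L^2}+\sup_{\lambda\le r}\lambda^{\frac12}\|Q_{>\lambda}\zeta\|_{L^2},&\|\zeta\|_W&=\sup_r\|\zeta\|_{W_r},\\
\|F\|_{X_r}&=\big\|r^{\frac1{10}}\min(|D_t|,r)^{\frac25}S(-t)F\big\|_{L^2},&\|\xi\|_Y&=\|\hd\xi\|_{U^2}.
\end{align*}
Elements of $W$ and $X_r$ are assumed to lie in $L^2$, but their $L^2$ norm is never used. We also put
\[
\|\zeta\|_*=\|\zeta\|_{L^\infty L^2}^{1/12}\|\zeta\|_W^{11/12},
\]
so that $\|\zeta\|_{L^\infty L^2}\le\|\zeta\|_*\le\|\zeta\|_W$. Comparing weights and using \eqref{emb}, we have for $\nu\le r$
\begin{gather}
\|F\|_{X_\nu}\le(\nu/r)^{\frac1{10}}\|F\|_{X_r},\qquad\|F\|_{X_r}\ls(r/\nu)^{\frac1{10}}(\|F\|_{X_\nu}+\|F\|_W),\label{X1}\\
\|Q_{\le r}F\|_{U^2}+r^{\frac12}\|Q_{>r}F\|_{L^2}\ls\|F\|_{X_r}\le r^{\frac12}\|F\|_{L^2}.\label{X2}
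\end{gather}
For disjoint intervals $I$ we have
\begin{equation}\label{concat}
\Big\|\sum_I1_IF_I\Big\|_{X_r}^2\ls\sum_I\|F_I\|_{X_r}^2 .
\end{equation}
Indeed, $X_r$ is a weighted sum of $L^2_t$ and $\dot H^{2/5}_t$, and \eqref{concat} is clear in $L^2_t$. In the Gagliardo norm of $\dot H^{2/5}_t$, the pairs of times that do not lie in a common interval contribute at most $C\sum_I\int_I\|F_I\|^2\operatorname{dist}(t,\partial I)^{-4/5}dt$. Hardy's inequality bounds this.

Interpolation between $L^2$ and $L^\infty L^2$ gives, for $24/11\le q\le\infty$,
\begin{equation}\label{Lq}
\|Q_{>\lambda}\zeta\|_{L^qL^2}+\lambda^{-1}\|\D Q_{\le\lambda}\zeta\|_{L^qL^2}\ls\lambda^{-1/q}\|\zeta\|_* .
\end{equation}
The same holds for $q=2$ with $\|\zeta\|_W$ on the right. Next let $h$ be a bounded scalar $C^1$ function on $I\times\R^2$, where $I$ is an interval, and extend $h$ and $dh$ by zero. Then
\begin{equation}\label{highmod}
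\lambda^{\frac12}\|Q_{>\lambda}(h\zeta)\|_{L^2}\ls\|h\|_{L^\infty}\|\zeta\|_W+\lambda^{-\frac12}\|A(dh)Q_{\le\lambda}\zeta\|_{L^2}.
\end{equation}
The part $hQ_{>\lambda}\zeta$ is estimated directly. By \eqref{null}, $\D(hQ_{\le\lambda}\zeta)$ equals $A(dh)Q_{\le\lambda}\zeta+h\D Q_{\le\lambda}\zeta$ plus at most two point masses in time, of size $\ls\|h\|_{L^\infty}\|\zeta\|_{L^\infty L^2}$. Dividing by the modulation gives \eqref{highmod}.

The next theorem contains all the dispersive information that we use.

\begin{theorem}\label{free}
Let $u$ be a free wave and $\zeta\in W$. In \textup{(1)--(3)} assume that $u$ has frequency $\sim\mu$ and that $\|u(0)\|_{L^2_x}=1$.
\begin{enumerate}
\item $\|u\|_{L^4L^\infty}\ls\mu^{3/4}$.
\item $\|u\wedge\zeta\|_{L^2}+(\mu/\nu)^{1/4}\|P_{\le\nu}(u\wedge\zeta)\|_{L^2}\ls\mu^{1/2}\|\zeta\|_*$ for $\nu\le\mu$.
\item $\lambda^{1/2}\|Q_{>\lambda}(u^i\zeta)\|_{L^2}\ls\mu(\lambda/\mu)^{1/8}\|\zeta\|_*$ for $\lambda\le\mu$.
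\item $\|u\wedge\zeta\|_{L^2}\ls\|u(0)\|_{\dot H^{1/2}}\|\zeta\|_W$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $|\omega|=1$, the matrix $\Lambda_\omega=\frac12(I-\omega_jA^j)$ is an orthogonal projection of rank one. A free wave of frequency $\sim\mu$ is a finite sum of waves
\[
\mathcal Tf=\int e^{i(x\cdot k-t|k|)}q(k)\hat f(k)\,dk,\qquad q=(I-\Lambda_\omega)e\,\beta(k/\mu),\quad\omega=k/|k|,
\]
and of their complex conjugates. Here $e$ is a constant vector and $\beta$ is an annular cutoff. It suffices to consider $\mathcal Tf$. To bound $\int\ip{u,\rho}$ we must bound the transpose $\mathcal T^*\rho$ in $L^2_x$. We have $\|\mathcal T^*\rho\|^2=c\sum_\ell I_\ell$, where
\[
I_\ell=\iint\beta_\ell(t-t')\int e^{i((x-x')\cdot k-(t-t')|k|)}\ip{q,\rho(z)}\overline{\ip{q,\rho(z')}}\,dk\,dz\,dz' .
\]
Here $\ell=2^j/\mu$ with $j\ge0$, and $(\beta_\ell)$ is a smooth dyadic partition of unity. On the support of $\beta_\ell$ we have $|t-t'|\le2\ell$, and also $|t-t'|\ge\ell/2$ unless $j=0$. Put
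\[
\kappa=(\mu\ell)^{-\frac12},\qquad\sigma=|x-x'|-|t-t'|,\qquad\omega_*=\operatorname{sgn}(t-t')\frac{x-x'}{|x-x'|}.
\]
Both $\sigma$ and $\omega_*$ are symmetric in $z,z'$.

\emph{The kernel.} Fix $z,z'$ in the support of $\beta_\ell$, and let $\theta\in[-\pi,\pi]$ be the angle from $\omega_*$ to $\omega$. Let $B(k)$ be supported in $|k|\sim\mu$. We say that $B$ has size $b$ and weight $n$ if its derivatives of order at most $10$ with respect to $\mu\partial_{|k|}$ and $\kappa\partial_\theta$ are $O(b\ip{\theta/\kappa}^n)$. We claim that for $n\le4$
\begin{equation}\label{kernel}
\Big|\int e^{i((x-x')\cdot k-(t-t')|k|)}B(k)\,dk\Big|\ls b\,\mu^2\kappa\ip{\mu\sigma}^{-2}.
\end{equation}
The phase is $\pm|k|F(\theta)$, where $F=\varrho\cos\theta-\tau$, $\varrho=|x-x'|$ and $\tau=|t-t'|$. Its gradient with respect to the two vector fields has size $\mathfrak m=\mu|F|+\mu\kappa|F'|$, and its higher derivatives are $O(\mathfrak m+\varrho/\ell)$. We have
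\begin{equation}\label{geom}
\ip{\mathfrak m}\gtrsim\varrho/\ell,\qquad\ip{\mathfrak m}^2\gtrsim\mu|\sigma|+\theta^2/\kappa^2 .
\end{equation}
This is trivial if $j=0$ and $\varrho\ls\ell$, so we may assume $\varrho+\tau\gtrsim\ell$. If $|F|+|F'|\gtrsim\varrho+\tau$, then $\mathfrak m\gtrsim\kappa^{-1}(\varrho+\tau)/\ell$, which gives \eqref{geom}. Otherwise $\varrho\sim\tau\sim\ell$ and $|\theta|\le1$. Then $\mathfrak m\gtrsim|\theta|/\kappa$ and $\mu|\sigma|\le\mu|F|+\mu\varrho\theta^2\ls\mathfrak m+\mathfrak m^2$, which again gives \eqref{geom}. Ten integrations by parts now gain the factor $\ip{\mathfrak m}^{-10}\ls\ip{\mu\sigma}^{-2}\ip{\theta/\kappa}^{-6}$, and \eqref{kernel} follows.

In particular the kernel of $\mathcal T\mathcal T^*$ is $O(\mu^{3/2}|t-t'|^{-1/2})$. The Hardy--Littlewood--Sobolev inequality gives (1).

\emph{The flux.} Put $\gd v=|\Lambda_{\omega_*}v|+\kappa|v|$. For fixed $z'$ let $\mathcal J=[t'-2\ell,t'+2\ell]$ and
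\[
\Fl(v)^2=\int_{\mathcal J\times\R^2}\mu\ip{\mu\sigma}^{-2}\gd{v(z)}^2\,dz .
\]
We have $A(d_z\sigma)=-2\operatorname{sgn}(t-t')\Lambda_{\omega_*}$ and $\mu\kappa^2\ell=1$. Multiply the identity $\partial_\alpha\ip{A^\alpha v,\bar v}=2\operatorname{Re}\ip{\D v,\bar v}$ by $\arctan(\mu\sigma)$ and integrate over $t>t'$ and over $t<t'$. This gives
\begin{equation}\label{flux}
\Fl(v)^2\ls\sup_{\mathcal J}\|v\|_{L^2_x}^2+\int_{\mathcal J}\|v\|_{L^2_x}\|\D v\|_{L^2_x}\,dt .
\end{equation}
Normalize $\|\zeta\|_*=1$ until the proof of (4). Then $\Fl(Q_{\le1/\ell}\zeta)\ls1$. By \eqref{flux}, H\"older's inequality and \eqref{Lq} with exponent $24/11$, we have $\Fl(Q_\lambda\zeta)^2\ls(\lambda\ell)^{1/12}$ for $\lambda\ge1/\ell$. Also $\Fl(Q_{>\mu}\zeta)^2\ls\mu\|Q_{>\mu}\zeta\|_{L^2(\mathcal J\times\R^2)}^2\ls(\mu\ell)^{1/12}$. Summing, we get
\begin{equation}\label{fluxW}
\Fl(\zeta)\ls(\mu\ell)^{1/24}.
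\end{equation}
Apply the Cauchy--Schwarz inequality, pairing $\gd{\zeta(z)}$ with $F(z')$ and $\gd{\zeta(z')}$ with $F(z)$. We obtain the Schur estimate
\begin{equation}\label{schur}
\iint_{|t-t'|\le2\ell}\mu^2\kappa\ip{\mu\sigma}^{-2}\gd{\zeta(z)}\gd{\zeta(z')}|F(z)||F(z')|\,dz\,dz'\ls\mu(\mu\ell)^{-\frac5{12}}\|F\|_{L^2}^2 .
\end{equation}

\emph{Proof of} (2). Take $\rho=FJ\zeta$ with a scalar $F$ such that $\|F\|_{L^2}=1$. The amplitude $q\wedge\zeta(z)=q\wedge\Lambda_\omega\zeta(z)$ has size $\gd{\zeta(z)}$ and weight $1$. By \eqref{kernel} and \eqref{schur},
\begin{equation}\label{Il}
|I_\ell|\ls\mu(\mu\ell)^{-5/12},
\end{equation}
and the sum is $O(\mu)$. If $F$ has frequency $\ls\nu$, then the boundedness of $\mathcal T$ at fixed time and Bernstein's inequality also give $|I_\ell|\ls\ell\|F\zeta\|_{L^2}^2\ls\ell\nu^2$. Use this for $\mu\ell\le(\mu/\nu)^{3/2}$ and \eqref{Il} otherwise. The sum is then $O(\mu(\nu/\mu)^{1/2})$.

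\emph{Proof of} (3). Put $L=\mu/\lambda$. The required $L^2$ bound is $\mu\lambda^{-1/2}L^{-1/8}$. By (1) and \eqref{Lq},
\[
\|u^iQ_{>\lambda}\zeta\|_{L^2}+\lambda^{-1}\|u^i\D Q_{\le\lambda}\zeta\|_{L^2}\ls\mu^{\frac34}\lambda^{-\frac14}=\mu\lambda^{-\frac12}L^{-\frac14}.
\]
So we may replace $\zeta$ by $Q_{\le\lambda}\zeta$. Test against $w$ of modulation $\ge\lambda$ with $\|w\|_{L^2}=1$, and write $w=\D v$ with $\|v\|_{L^2}\ls\lambda^{-1}$. The term $\int u^i\ip{\D\zeta,v}$ has just been estimated. It remains to bound $\int u^i\rho$ for the scalar density
\[
\rho=\ip{\zeta,w}+\ip{\D\zeta,v}=\partial_\alpha\ip{A^\alpha\zeta,v}.
\]
Let $\mathfrak g(t)=\|w(t)\|_{L^2_x}+\lambda\|v(t)\|_{L^2_x}$. Then $\|\mathfrak g\|_{L^2_t}\ls1$ and $\|\rho(t)\|_{L^1_x}\ls\mathfrak g(t)$. We estimate $I_\ell$ in three ways.

First, \eqref{kernel} gives $|I_\ell|\ls\mu^2\kappa\ell$. The sum over $\ell\le1/\lambda$ is therefore $O(\mu^2\lambda^{-1}L^{-1/2})$.

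Second, let $\ell>1/\lambda$ and integrate by parts in $z$. This produces the amplitude $2i|k|\ip{\Lambda_\omega\zeta,\Lambda_\omega v}$, together with a term $O(\ell^{-1}|\zeta||v|)$ from $\beta_\ell$. Both have size $\mu\gd\zeta\gd v$ and weight $2$, since $\ell^{-1}=\mu\kappa^2$. By \eqref{flux}, $\Fl(v)^2\ls\lambda^{-1}\|\mathfrak g\|_{L^2(\mathcal J)}^2$. With \eqref{kernel} and \eqref{fluxW} this yields
\[
|I_\ell|\ls\mu^2\kappa(\mu\ell)^{\frac1{24}}\lambda^{-\frac12}\int\mathfrak g(t')\|\mathfrak g\|_{L^2(t'-2\ell,t'+2\ell)}\,dt'\ls\mu^2\lambda^{-1}L^{-\frac12}(\mu\ell)^{\frac1{24}}.
\]

Third, integrate by parts in both $z$ and $z'$, and use \eqref{schur} with $F=\mu|v|$. This gives
\[
|I_\ell|\ls\mu^2\lambda^{-1}L(\mu\ell)^{-\frac5{12}}.
\]
Use the second bound for $\mu\ell\le L^3$ and the third for $\mu\ell>L^3$. The total is $O(\mu^2\lambda^{-1}L^{-1/4})$, as required.

\emph{Proof of} (4). Let $\|\zeta\|_W=1$, and let $u$ be as in (1)--(3). Let $F$ be a scalar with $\|F\|_{L^2}=1$ whose space-time Fourier support is at distance $\sim\lambda$ from the cone. It suffices to show that
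\begin{equation}\label{offdiag}
\Big|\int F\,u\wedge\zeta\Big|\ls\mu^{\frac12}\min(\lambda/\mu,\mu/\lambda)^{\frac1{12}}.
\end{equation}
Indeed, (4) then follows from Plancherel's theorem and Schur's test in $\lambda,\mu$. For $\lambda\sim\mu$ we use (2). For $\lambda\gg\mu$ only $Q_{>c\lambda}\zeta$ contributes, which gives the bound $\mu\lambda^{-1/2}$. So let $\lambda\ll\mu$.

Suppose first that $v$ is a free wave with $\|v(0)\|_{L^2_x}=1$. We claim that the part of $u\wedge v$ within distance $\lambda'$ of the cone has $L^2$ norm $O((\lambda'\mu)^{1/4})$. We argue as in \cite{KM}. Write the space-time frequencies of $u$ and $v$ as $\tau_j(-1,\omega_j)$, where $\tau_j\in\R$ and $|\tau_1|\sim\mu$, and write their sum as $(-\tau,k)$. The polarizations lie in $\ker\Lambda_{\omega_j}$, so the squared symbol of the wedge product is $\frac12(1-\omega_1\cdot\omega_2)$. By the Cauchy--Schwarz inequality we need
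\[
\int\delta(\tau-\tau_1-\tau_2)(1-\omega_1\cdot\omega_2)|\tau_1|\,d\tau_1\,d\omega_1\ls(\lambda'\mu)^{\frac12},\qquad\tau_2=\pm|k-\tau_1\omega_1| .
\]
Since $\partial_{\tau_1}(\tau_1+\tau_2)=1-\omega_1\cdot\omega_2$, the integral is at most $C\mu$ times the measure of the set of $\omega_1$ that occur. This settles $\lambda'\gtrsim\mu$. In general $2\tau_1(\tau-k\cdot\omega_1)=\tau^2-|k|^2$. For $\lambda'\ll\mu$ this forces $|\tau-k\cdot\omega_1|\ls|k|\lambda'/\mu$, so the set has measure $O((\lambda'/\mu)^{1/2})$. The claim follows.

Now choose a real Schwartz function $\varphi$ with compactly supported Fourier transform and $\int\varphi^4=1$. Put $\varphi_s(t)=\varphi(\lambda(t-s))$ and $b(t-t')=\lambda\int\varphi_s^2(t)\varphi_s^2(t')\,ds$. Insert $1=(1-b)+b$ in the formula for $\|\mathcal T^*(FJ\zeta)\|^2$. Since $|1-b(t)|\ls\min(1,\lambda|t|)$, the proof of \eqref{Il} bounds the first part by $C\mu(\lambda/\mu)^{5/12}$. The second part equals
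\[
\lambda\int\|\mathcal T^*(\varphi_sF\cdot J\varphi_s\zeta)\|_{L^2_x}^2\,ds .
\]
Split $\varphi_s\zeta$ into pieces of modulation $\ls\lambda'$, where $\lambda'=\lambda,2\lambda,\dots$. By \eqref{highmod} we can take each piece to have $L^2$ norm $O(\lambda'^{-1/2})$. It is then an average, of bounded total mass, of free waves multiplied by $e^{i\tau t}$ with $|\tau|\ls\lambda'$. By the claim it contributes at most $C(\lambda'\mu)^{1/4}\|\varphi_sF\|_{L^2}$ to $\|\mathcal T^*(\cdot)\|_{L^2_x}$. By (1) and Bernstein's inequality in the distance to the cone, it also contributes at most
\[
C\mu^{\frac34}\lambda'^{-\frac12}\|\varphi_sF\|_{L^4L^2}\ls\mu^{\frac34}\lambda'^{-\frac12}\lambda^{\frac14}\|\varphi_sF\|_{L^2}.
\]
The smaller of the two bounds sums to $O(\mu^{1/2}(\lambda/\mu)^{1/12}\|\varphi_sF\|_{L^2})$. Since $\lambda\int\|\varphi_sF\|_{L^2}^2ds\ls1$, we obtain \eqref{offdiag}.
\end{proof}

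We collect these bounds in one norm. For a spinor $u$ put
\begin{multline*}
\|u\|_{Z_r}=\|u\|_{W_r}+r^{-1}\|u\|_{L^\infty}+r^{-\frac34}\|u\|_{L^4L^\infty}\\
+\sup_{\|\zeta\|_*\le1}\ \sup_{\nu\le r,\ i}\Big(r^{-\frac12}\|u\wedge\zeta\|_{L^2}+r^{-\frac12}(r/\nu)^{\frac1{10}}\|P_{\le\nu}(u\wedge\zeta)\|_{L^2}+r^{-1}\|u^i\zeta\|_{X_r}\Big).
\end{multline*}
For a scalar coefficient $h$ put
\[
\|h\|_\M=\|h\|_{L^\infty}+\|\nabla h\|_{L^\infty L^2}+\|h\|_{W\to W},\qquad\|h\|_{\M_r}=\|h\|_\M+\|h\|_{W\to X_r}.
\]
Then $\M$ is an algebra, $\|hh'\|_{\M_r}\ls\|h\|_{\M_r}\|h'\|_\M$, and $\|h\|_{\M_r}\ls(r/\nu)^{1/10}\|h\|_{\M_\nu}$ for $\nu\le r$. All our norms are invariant under spatial translations. Hence Fourier multipliers with integrable kernels act boundedly on them.

\begin{corollary}\label{cor}
\begin{enumerate}
\item If $u$ has frequency $\sim r$, then $\|u\|_{Z_r}\ls\|u\|_{U^2}$ and $\|hu\|_{Z_r}\ls\|h\|_\M\|u\|_{U^2}$.
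\item If $u$ has frequency $\sim r$, then $\|u\|_{Z_r}\ls\|u\|_{L^\infty L^2}+\|u\|_{X_r}$.
\item We have $\|\xi\wedge\zeta\|_{L^2}\ls\|\xi\|_Y\|\zeta\|_W$. If $\xi$ has frequency $\ls r$, then
\[
\|\xi\wedge\zeta\|_{L^2}+r^{-\frac12}\|\xi^i\zeta\|_{X_r}+r^{-\frac12}\|\zeta^i\xi\|_{X_r}\ls\|\xi\|_Y\|\zeta\|_{W_r}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For free waves use Theorem \ref{free}, noting that $\frac18>\frac1{10}$. The estimates pass to atoms by \eqref{concat}. The factor $h$ is moved onto $\zeta$, using $\|h\zeta\|_*\le\|h\|_\M\|\zeta\|_*$.

(2) By \eqref{X2}, part (1) applies to $Q_{\le r}u$. Let the right side be $1$. Then $v=Q_{>r}u$ satisfies $\|v\|_{L^2}\ls r^{-1/2}$ and $\|v\|_{L^\infty L^2}\ls1$. Bernstein's inequality gives $\|v\|_{L^2L^\infty}\ls r^{1/2}$, $\|v\|_{L^\infty}\ls r$ and $\|P_{\le\nu}(v\wedge\zeta)\|_{L^2}\ls\nu r^{-1/2}\|\zeta\|_*$. These bounds control $\|v\|_{Z_r}$.

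(3) The first estimate is Theorem \ref{free}(4) on atoms. For the second, note that $\|\xi\|_{L^\infty}\ls r^{1/2}\|\xi\|_Y$, which disposes of $Q_{>r}\zeta$. So we may assume $\zeta\in W$. If $u$ is a normalized free wave of frequency $\sim\nu\ls r$, then the columns of $\tilde A(du^i)$ are free waves too. By Theorem \ref{free}(2),(3), \eqref{highmod} and \eqref{X1},
\[
\|u^i\zeta\|_{X_r}\ls\nu(r/\nu)^{1/10}\|\zeta\|_W .
\]
This passes to $\xi_\nu$ by \eqref{concat}, and we sum in $\nu$ using $\|\xi_\nu\|_{U^2}\ls\nu^{-1/2}\|\xi\|_Y$. The bound for $\zeta^i\xi$ follows from the other two by \eqref{F1} and \eqref{X2}.
\end{proof}

\subsection{Nonlinear estimates}
Fix $T>0$. Functions defined on the strip $[0,T)\times\R^2$ are differentiated there and then extended by zero. For a smooth real scalar $u$ of frequency $\sim r$ on the strip, and for a source $F$, put
\[
|u|_r=\|\tilde A(du)\|_{Z_r},\qquad\|F\|_N=\sup_{\|w\|_W\le1}\Big|\int_0^T\!\!\int\ip{F,w}\Big|.
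\]
Note that $|\nabla u|_r\ls r|u|_r$ and $|\delta_yu|_r\ls\min(1,r|y|)|u|_r$.

\begin{lemma}\label{mult}
Let $|u|_r=1$. Then
\begin{gather}
\|u\|_{\M_r}+r\|u\|_{L^\infty L^2}\ls1,\quad\|u\zeta\|_{X_r}\ls\|\zeta\|_*,\quad\|A(du)\zeta\|_{L^2}\ls r^{\frac12}\|\zeta\|_W,\label{m1}\\
\|u\xi\|_{X_r}\ls r^{-\frac12}\|\xi\|_Y,\label{m2}\\
\Big|\int\ip{A(du)\zeta,w}\Big|\ls\|\zeta\|_W\|w\|_{X_r}.\label{m3}
\end{gather}
If $\zeta$ has frequency $\ls\nu\le r$, then also
\begin{equation}\label{m4}
\|A(du)\zeta\|_N\ls(\nu/r)^{\frac1{100}}(\|\zeta\|_W+\|\zeta\|_{X_\nu}).
\end{equation}
\end{lemma}

\begin{proof}
The function $ru$ is obtained from the entries of $\tilde A(du)$ by multipliers with uniformly integrable kernels. So \eqref{m1} follows from the definition of $Z_r$ and from \eqref{highmod}. For \eqref{m2}, treat $P_{\le r}\xi$ by the bound for $\zeta^i\xi$ in Corollary \ref{cor}(3). Treat the rest by \eqref{m1}, since $\|\xi-P_{\le r}\xi\|_W\ls r^{-1/2}\|\xi\|_Y$.

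Denote the integral in \eqref{m3} by $\mathcal I(\zeta,w)$. It is symmetric, and by \eqref{null}
\[
\mathcal I(\zeta,w)=\Big[\int u\ip{\zeta,w}\,dx\Big]_0^T-\int\ip{u\zeta,\D w}-\int\ip{\D\zeta,uw}.
\]
Suppose that $\zeta$ and $w$ have modulation $\ls\lambda\le r$ and $W$ norm $O(1)$. Then $\D\zeta$ and $\D w$ have norm $O((\lambda/r)^{1/10})$ in the dual of $X_r$. Hence
\begin{equation}\label{ibp}
|\mathcal I(\zeta,w)|\ls(\lambda/r)^{\frac1{10}}+\min(1,r^{-1}\|\zeta\|_{L^\infty}).
\end{equation}
To prove \eqref{m3}, split both functions at modulation $r$. By \eqref{X2} and \eqref{emb}, $\|Q_{\le r}w\|_W\ls\|w\|_{X_r}$. A term containing $Q_{>r}$ is bounded by putting that factor in $L^2$ and using the last estimate in \eqref{m1}. The remaining term is bounded by \eqref{ibp}.

For \eqref{m4}, let $\|\zeta\|_W+\|\zeta\|_{X_\nu}=\|w\|_W=1$, and split at modulation $\lambda=r(\nu/r)^{1/10}$. The definition of $Z_r$ gives
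\[
|\mathcal I(Q_{>\lambda}\zeta,w)|\ls\lambda^{-\frac12}\|P_{\le C\nu}(A(du)w)\|_{L^2}\ls(r/\lambda)^{\frac12}(\nu/r)^{\frac1{10}}=(\nu/r)^{\frac1{20}}.
\]
Next, $Q_{\le\lambda}\zeta$ is the sum of $Q_{\le\nu}\zeta$, whose $Y$ norm is $O(\nu^{1/2})$, and a function whose $L^2L^\infty$ norm is $O(\nu^{1/2})$. Since $\|\tilde A(du)\|_{W_r}\le1$, Corollary \ref{cor}(3) gives $\|A(du)Q_{\le\lambda}\zeta\|_{L^2}\ls\nu^{1/2}$. Thus $|\mathcal I(Q_{\le\lambda}\zeta,Q_{>\lambda}w)|\ls(\nu/\lambda)^{1/2}$. By \eqref{ibp}, the last term is $O((\lambda/r)^{1/10}+\nu/r)$.
\end{proof}

We can now estimate every term of the system.

\begin{theorem}\label{nonlin}
Let $\|h\|_\M\le1$, let $e$ be a constant unit vector, and let $\xi,\xi',\xi'',\xi'''$ have $Y$ norm at most $1$. If $u,v$ have frequencies $\sim r$ and $\sim\nu$ with $\nu\le r$, then
\begin{align}
\|hu\,A(dv)\zeta\|_N&\ls(\nu/r)^{\frac1{10}}|u|_r|v|_\nu\|\zeta\|_W,\label{N1}\\
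\|\hd(hu\,A(dv)\xi)\|_N&\ls(\nu/r)^{\frac1{10}}|u|_r|v|_\nu\,(1+r^{-1}\|\nabla h\|_\M).\label{N2}
\end{align}
Moreover, for $v=\sum_\mu v_\mu$,
\begin{gather}
\|\hd(h(\xi\wedge\xi')J\xi'')\|_N+\|h(\xi\wedge\xi')(\xi''\wedge\xi''')e\|_N\ls1,\label{N3}\\
\|h\ip{A(dv)\xi,\xi'}e\|_N\ls\|\tilde A(dv)\|_W+\Big(\sum_\mu|v_\mu|_\mu^2\Big)^{\frac12}.\label{N4}
\end{gather}
\end{theorem}

\begin{proof}
Let $w$ be a test function with $\|w\|_W=1$. We use the sequence $b_\nu=\nu^{1/2}(\|\xi_\nu\|_{U^2}+\|\xi'_\nu\|_{U^2}+\|\xi''_\nu\|_{U^2})$, which has bounded $\ell^2$ norm.

By \eqref{X1} and \eqref{m1}, $\|uhw\|_{X_\nu}\ls(\nu/r)^{1/10}|u|_r$. So \eqref{N1} follows from \eqref{m3}.

For \eqref{N2} put $\mathcal V=huA(dv)$. Apply \eqref{m3} to the pair $hw$, $u\xi$, and use \eqref{m2} and \eqref{X1}. This gives
\[
\|\mathcal V\xi\|_N\ls r^{-\frac12}(\nu/r)^{\frac1{10}}|u|_r|v|_\nu .
\]
By Leibniz' rule, $(\delta_y\mathcal V)\tau_y\xi$ obeys the same bound with the extra factor $\min(1,r|y|)(1+r^{-1}\|\nabla h\|_\M)$. By \eqref{half},
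\[
\hd(\mathcal V\xi)=\mathcal V\hd\xi-c\int(\delta_y\mathcal V)\tau_y\xi\,\frac{dy}{|y|^{5/2}}.
\]
The first term is covered by \eqref{N1}. For the second we use $\int\min(1,r|y|)|y|^{-5/2}dy\sim r^{1/2}$.

For \eqref{N3}, Corollary \ref{cor}(3) gives
\[
\|\delta_y(\xi\wedge\xi')\|_{L^2}\ls\|\delta_y\xi\|_W+\|\delta_y\xi'\|_W\ls\sum_\nu\min(1,\nu|y|)\nu^{-\frac12}b_\nu .
\]
By \eqref{half} and \eqref{prodlaw}, $f=h\,\xi\wedge\xi'$ is therefore bounded in $L^2\dot H^{1/2}\subset L^2L^4$. Hence the quartic term is bounded in $L^1L^2$. For the cubic term write
\[
\hd(f\xi'')=(\hd f)\xi''+f\hd\xi''-c\int\delta_yf\,\delta_y\xi''\frac{dy}{|y|^{5/2}},
\]
and take the wedge product with $w$. The first term is bounded because $\xi''\wedge w\in L^2$. In the second we apply \eqref{F2} with $\zeta=\hd\xi''\in W$, and get products of two $L^2$ functions by Corollary \ref{cor}(3). In the third, Corollary \ref{cor}(1) bounds the contribution of $f_\mu$ and $\xi''_\nu$ by
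\[
\|f_\mu\|_{L^2}\,b_\nu\min(1,\mu/\nu)^{\frac1{10}}\int\min(1,\mu|y|)\min(1,\nu|y|)\frac{dy}{|y|^{5/2}}\ls\min\Big(\frac\mu\nu,\frac\nu\mu\Big)^{\frac1{10}}\mu^{\frac12}\|f_\mu\|_{L^2}\,b_\nu .
\]
This is summable by Schur's test.

For \eqref{N4} we absorb $h$ into $w$. By \eqref{F1},
\[
\ip{A(dv)\xi,\xi'}\ip{e,w}=\ip{A(dv)\zeta,w}+(\xi'\wedge w)\ip{A(dv)\xi,Je},\qquad\zeta=\ip{e,\xi'}\xi .
\]
The integral of the last term is $O(\|\tilde A(dv)\|_W)$ by Corollary \ref{cor}(3). Write $\zeta=\sum_\nu\zeta^{(\nu)}$, where
\[
\zeta^{(\nu)}=\ip{e,\xi'_{\le\nu}}\xi_\nu+\ip{e,\xi'_\nu}\xi_{\le\nu/2}
\]
has frequency $\ls\nu$. We claim that $\|\zeta^{(\nu)}\|_{X_\nu}+\|\zeta^{(\nu)}\|_W\ls b_\nu$. Corollary \ref{cor}(3) gives the $X_\nu$ bound, and this controls the modulations $\lambda\ls\nu$ in $W$. The $L^\infty L^2$ bound follows from Bernstein's inequality. An output modulation $\lambda\gg\nu$ requires a factor of modulation $\gtrsim\lambda$. We put that factor in $L^2_t$ and the low frequency factor in $L^\infty_x$, and obtain $O(\lambda^{-1/2}b_\nu)$. This proves the claim.

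Now use \eqref{m3} and \eqref{X1} for $\mu\le\nu$, and \eqref{m4} for $\mu>\nu$. We get
\[
\Big|\int\ip{A(dv_\mu)\zeta^{(\nu)},w}\Big|\ls\min(\mu/\nu,\nu/\mu)^{\frac1{100}}|v_\mu|_\mu b_\nu ,
\]
and Schur's test finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
The form \eqref{sys} is preserved by $z\mapsto-z$, so we consider $t\ge0$. The classical local theory gives a unique smooth solution on a maximal interval $[0,T^*)$, and $(\phi-p,\psi)$ has compact support at each time. The nonlinearities in \eqref{sys} have degree at most four in $(\Phi,\psi)$. Hence energy and Moser estimates show that $T^*=\infty$ as soon as
\begin{equation}\label{crit}
\sup_{T<T^*}\|(\Phi,\psi)\|_{L^4([0,T];L^\infty_x)}<\infty .
\end{equation}
Fix $T<T^*$ and put
\[
\mathbf a=\Big(\sum_\mu\|\Phi_\mu\|_{Z_\mu}^2\Big)^{\frac12},\qquad a_r=\sum_{r/8\le\mu\le8r}\|\Phi_\mu\|_{Z_\mu}.
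\]
Then $\sup_ra_r+\|a_r\|_{L^2(dr/r)}\ls\mathbf a$.

\emph{Step 1: the gauge.} For $r>0$ let $\phi^r=p+P_{\le r}(\phi-p)$, and let a dot denote $r\partial_r$. The components of $\dot\phi^r$ have frequency $\sim r$, and $|\dot\phi^r|_r\ls a_r$. Define $G^r\in O(m)$ at each point $z$ by
\[
\dot G^r=G^r\varpi(\phi^r)\dot\phi^r,\qquad G^0=I,
\]
and put $G=G^\infty$. On the strip, $\dot\phi^r$ and each of its derivatives is $O(\min(r^2,r^{-1}))$. So $G^r$ is well defined and smooth for $0\le r\le\infty$. It does not depend on $T$. The pair $\Theta^r=(\phi^r,G^r)$ stays in a fixed compact set, and we write $\Theta=\Theta^\infty$.

Consider the connection $\varpi(\phi^r)d\phi^r$ in the variables $(r,z)$. In the gauge $G^r$ its $r$-component vanishes, and its space-time part is
\[
E^r=G^r\varpi(\phi^r)d\phi^r(G^r)^{-1}-dG^r(G^r)^{-1}.
\]
Hence $\dot E^r=G^r\mathcal F(\phi^r)(\dot\phi^r,d\phi^r)(G^r)^{-1}$, where $\mathcal F=d\varpi+\varpi\wedge\varpi$ is the curvature. In the schematic notation of \eqref{sys},
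\begin{equation}\label{E}
E^r=\int_0^rH(\Theta^{r'})\,\dot\phi^{r'}d\phi^{r'}\frac{dr'}{r'},\qquad d\phi^{r'}=\int_0^{r'}d\dot\phi^\nu\,\frac{d\nu}\nu .
\end{equation}
With $E=E^\infty$, the unknowns $\chi=G\Phi$ and $\xi=G\psi$ satisfy
\begin{equation}\label{gauged}
\begin{cases}
\D\chi=-A(E)\chi+H(\Theta)\ip{A(d\phi)\xi,\xi}I+H(\Theta)(\xi\wedge\xi)(\xi\wedge\xi)I,\\
\D\xi=-A(E)\xi+H(\Theta)(\xi\wedge\xi)J\xi .
\end{cases}
\end{equation}
Furthermore, $r\partial_r\big(dG^r(G^r)^{-1}\big)=G^r\,d\big(\varpi(\phi^r)\dot\phi^r\big)(G^r)^{-1}$. For every smooth $H$ we thus have, schematically,
\begin{align}
r\partial_r\big(H(\Theta^r)\big)&=H(\Theta^r)\dot\phi^r,\label{dr}\\
d\big(H(\Theta^r)\big)&=H(\Theta^r)\int_0^r\big(H(\Theta^\nu)\,d\dot\phi^\nu+H(\Theta^\nu)\,\dot\phi^\nu d\phi^\nu\big)\frac{d\nu}\nu .\label{dz}
\end{align}

\emph{Step 2: the coefficients.} Assume $\mathbf a\le1$. We claim that for every smooth $H$
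\begin{equation}\label{moser}
\sup_{0\le r\le\infty}\|H(\Theta^r)\|_\M\ls1 .
\end{equation}
By \eqref{E} and \eqref{m1}, $\|E^r\|_{L^\infty L^2}\ls\iint_{\nu\le r'}(\nu/r')a_\nu a_{r'}\frac{d\nu}\nu\frac{dr'}{r'}\ls1$. Also $\|d\phi^r\|_{L^\infty L^2}\ls\mathbf a$. The definition of $E^r$ then gives $\|\nabla\Theta^r\|_{L^\infty L^2}\ls1$.

It remains to bound the operator norm on $W$. On the range of $\Theta^r$, each smooth $H$ is a Fourier series over a fixed lattice, with rapidly decaying coefficients. Let
\[
K=\sup_{r,n}\ip n^{-12}\|e^{in\cdot\Theta^r}\|_{W\to W},
\]
where $n$ runs over the lattice. This is finite by \eqref{highmod}, since $d\Theta^r$ is bounded on the strip uniformly in $r$. We have $\|H(\Theta^r)e^{in\cdot\Theta^r}\|_{W\to W}\ls K\ip n^{12}$. So if $\|\zeta\|_W=1$, then
\[
\|H(\Theta^r)e^{in\cdot\Theta^r}\zeta\|_*\ls K^{\frac{11}{12}}\ip n^{11}.
\]
Fix a modulation $\lambda$. Formula \eqref{dz} and \eqref{m1} give $\|A(d\Theta^r)\zeta\|_{L^2}\ls r^{1/2}$; this uses only the $L^\infty$ norms of the coefficients. By \eqref{highmod},
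\[
\lambda^{\frac12}\|Q_{>\lambda}(e^{in\cdot\Theta^r}\zeta)\|_{L^2}\ls\ip n\qquad\text{for }r\le\lambda .
\]
For $r>\lambda$, integrate \eqref{dr} from $\lambda$ to $r$ and use \eqref{m1}, \eqref{X1} and \eqref{X2}. The left side increases by at most
\[
C|n|\int_\lambda^\infty(\lambda/\nu)^{\frac1{10}}a_\nu K^{\frac{11}{12}}\ip n^{11}\frac{d\nu}\nu\ls K^{\frac{11}{12}}\ip n^{12}.
\]
Hence $K\ls1+K^{11/12}$, so $K\ls1$, and \eqref{moser} follows.

Inserting \eqref{moser} and $\|\dot\phi^\nu\|_{\M_\nu}\ls a_\nu$ into \eqref{dz}, we also obtain
\begin{equation}\label{grad}
\|\nabla(H(\Theta^r))\|_\M\ls\int_0^r\nu a_\nu\frac{d\nu}\nu,\qquad\|\nabla(H(\Theta^r))\|_{\M_r}\ls r\int_0^r\Big(\frac\nu r\Big)^{\frac9{10}}a_\nu\frac{d\nu}\nu .
\end{equation}

\emph{Step 3: from $\chi$ back to $\Phi$.} Still assuming $\mathbf a\le1$, we show that
\begin{equation}\label{back}
\|\Phi_\mu\|_{Z_\mu}\ls\|\chi_\mu\|_{U^2}+\|\chi\|_W\int_0^\infty\min\Big((\nu/\mu)^{\frac9{10}},(\mu/\nu)^{\frac1{10}}\Big)a_\nu\frac{d\nu}\nu .
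\end{equation}
Put $h=(G^\mu)^{-1}$, and let $\tilde P$ be a projection to frequency $\sim\mu$ which fixes $\Phi_\mu$. Then
\[
\Phi_\mu=\tilde P(h\chi_\mu)+\tilde P\big((h\chi)_\mu-h\chi_\mu\big)+\big((G^{-1}-h)\chi\big)_\mu .
\]
The first term is bounded by Corollary \ref{cor}(1) and \eqref{moser}. By Corollary \ref{cor}(2), it suffices to bound the other two in $X_\mu\cap L^\infty L^2$.

If $k_\mu$ is the kernel of $f\mapsto f_\mu$, the commutator equals $\int k_\mu(y)(\delta_yh)\tau_y\chi\,dy$. Its norm is $O(\mu^{-1}\|\nabla h\|_{\M_\mu}\|\chi\|_W)$, and we apply \eqref{grad}. By \eqref{dr}, the last term is an integral over $\nu\ge\mu$ of terms $(\dot\phi^\nu H(\Theta^\nu)\chi)_\mu$. By \eqref{X1} and \eqref{m1}, their $X_\mu$ norm is $O((\mu/\nu)^{1/10}a_\nu\|\chi\|_W)$. By Bernstein's inequality, their $L^\infty L^2$ norm is $O((\mu/\nu)a_\nu\|\chi\|_W)$. This proves \eqref{back}.

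\emph{Step 4: the critical bound.} Put
\[
\mathbf b[\chi]=\|\chi(0)\|_{L^2_x}+\|\D\chi\|_N,\qquad\mathbf c[\xi]=\|\xi(0)\|_{\dot H^{1/2}}+\|\hd\D\xi\|_N .
\]
By \eqref{dual} and \eqref{emb}, $\|\chi\|_{U^2}\ls\mathbf b$ and $\|\xi\|_Y\ls\mathbf c$. Suppose $\mathbf a\le1$. Then $\|\Phi\|_W\ls\mathbf b$ by \eqref{moser}, and $\|\xi(0)\|_{\dot H^{1/2}}\ls\ep$ by \eqref{prodlaw}. Apply Theorem \ref{nonlin} to \eqref{gauged}, using \eqref{E}, \eqref{moser}, \eqref{grad} and
\[
\iint_{\nu\le r}(\nu/r)^{\frac1{10}}a_\nu a_r\frac{d\nu}\nu\frac{dr}r\ls\mathbf a^2 .
\]
Together with the square sum of \eqref{back}, this gives
\begin{equation}\label{boot}
\mathbf b\ls\ep+\mathbf a^2\mathbf b+(\mathbf a+\mathbf b)\mathbf c^2+\mathbf c^4,\qquad\mathbf c\ls\ep+\mathbf a^2\mathbf c+\mathbf c^3,\qquad\mathbf a\ls\mathbf b+\mathbf a\mathbf b .
\end{equation}

These three quantities are continuous in $T$. For $\mathbf b$ and $\mathbf c$ this follows from $\|F\|_N\le\|F\|_{L^1L^2}$. For $\mathbf a$, Bernstein's inequality shows that a time interval of length $\tau$ contributes at most $C((\mu\tau)^{1/4}+(\mu\tau)^{1/2})\|\Phi_\mu\|_{L^\infty L^2}$ to the parts of $\|\Phi_\mu\|_{Z_\mu}$ which involve time integration. Also $\|\Phi_\mu\|_{L^\infty L^2}=O(\min(\mu,\mu^{-2}))$, locally uniformly in $T<T^*$. The same bounds show that $\mathbf a+\mathbf b+\mathbf c\ls\ep$ for small $T$. If $\ep_0$ is small, \eqref{boot} and continuity now give
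\begin{equation}\label{small}
\mathbf a+\mathbf b+\mathbf c\ls\ep\qquad\text{for all }T<T^* .
\end{equation}

\emph{Step 5: higher regularity.} Let $s=\frac45$ and
\[
\mathcal A=\sup_rr^sa_r,\qquad\mathcal R=\sup_y|y|^{-s}\big(\mathbf b[\delta_y\chi]+\mathbf c[\delta_y\xi]\big).
\]
Both are finite, since the solution is smooth and compactly supported on the strip. The kernel $k_\mu$ has mean zero, so $\|\chi_\mu\|_{U^2}+\|\xi_\mu\|_Y\ls\mu^{-s}\mathcal R$. Since $s<\frac9{10}$, \eqref{back} gives $\mathcal A\ls\mathcal R+\ep\mathcal A$. Hence $\mathcal A\ls\mathcal R$.

Next we estimate the differences of all factors in \eqref{gauged}. We have $|\delta_y\dot\phi^\nu|_\nu\ls\min(1,\nu|y|)a_\nu$, and likewise for the dyadic pieces of $\phi$. The right side has norm $O(\mathcal A|y|^s)$ in $L^1\cap L^\infty(d\nu/\nu)$. For the coefficients,
\[
\|\delta_yH(\Theta^r)\|_\M+r^{-1}\|\delta_y\nabla(H(\Theta^r))\|_\M\ls\mathcal A|y|^s .
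\]
For the first term this follows from \eqref{grad} when $r\le1/|y|$, and by integrating \eqref{dr} from $1/|y|$ when $1/|y|<r\le\infty$. The bound for the second term then follows from \eqref{dz} and Leibniz' rule. In particular $\|\delta_y\Phi\|_W\ls\mathcal R|y|^s$.

Apply $\delta_y$ to \eqref{gauged} and use Theorem \ref{nonlin} again. Each term contains one differenced factor and at least two other factors of size $O(\ep)$. Therefore
\[
\mathcal R\ls C_0+\ep^2(\mathcal R+\mathcal A),
\]
where $C_0<\infty$ depends only on $\chi(0)$ and $\xi(0)$. We conclude that $\mathcal A+\mathcal R\ls C_0$, uniformly in $T$.

\emph{Step 6: conclusion.} Since $|\psi|=|\xi|$ and $s>\frac34$, Corollary \ref{cor}(1) and Steps 4 and 5 give
\[
\|\Phi\|_{L^4L^\infty}+\|\psi\|_{L^4L^\infty}\ls\sum_\mu(\mu^{\frac34}+\mu^{\frac14})\min(\ep,C_0\mu^{-s}).
\]
The sum converges and is independent of $T$. So \eqref{crit} holds and $T^*=\infty$. The bound on $d\phi$ and $\psi$ follows from \eqref{small}, \eqref{moser} and \eqref{prodlaw}. Finally, by \eqref{small} and \eqref{emb}, the functions $S(-t)\chi(t)$ and $S(-t)\hd\xi(t)$ have finite quadratic variation on $[0,\infty)$. Hence they converge in $L^2_x$ as $t\to\infty$, which is the scattering statement.
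\end{proof}

\end{document}
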